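\documentclass[11pt]{amsart}
\usepackage[parfill]{parskip}
\usepackage{amssymb,amsthm,fullpage}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{ex}{Example}
\newcommand{\tb}{\operatorname{tb}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Cont}{\operatorname{Cont}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}

\title{Universality and Undecidability for Loose Legendrian Links in 3-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finite connected complex is a homotopy retract of the space of overtwisted contact structures on some closed 3-manifold, by means of a family that contracts through plane fields. Consequently every finitely presented group acts freely on a set of formally isotopic loose Legendrian unknots, taken up to Legendrian isotopy. We obtain a closed overtwisted 3-manifold in which (1) the contact mapping class group contains every finitely presented group, (2) Legendrian isotopy of loose unknots is undecidable, and (3) there are infinitely many distinct loose links that are isotopic as pseudo-Legendrian links and have the same proper sublinks.
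\end{abstract}

\maketitle

\section{Introduction}

The classification of loose Legendrian links rests on Eliashberg's theorem that contact structures with a \emph{fixed} overtwisted disk have the weak homotopy type of the corresponding plane fields \cite{El89}. It implies that loose links are classified up to contactomorphism by homotopy-theoretic data \cite{EF,Et,Ch}. The same is true up to Legendrian isotopy for links that miss a \emph{common} overtwisted disk \cite{Dy}, \cite[Theorem 7.19]{CE}. Cahn--Chernov \cite{CC} and Cahn--Chatterjee--Chernov \cite{CCC} express these data through links transverse to a co-orienting vector field $V$, called \emph{pseudo-Legendrian} links. They find many non-simple loose knots and links, all distinguished by their pseudo-Legendrian classes.

Much less is known when no disk is fixed. To determine the contactomorphism group of an overtwisted 3-manifold is Problem 31 in the list of Etnyre and Ng \cite{EN}. As explained in \cite{F}, this amounts to describing the space of overtwisted contact structures. Chekanov and Vogel \cite{V} showed that the disk cannot be forgotten: one overtwisted structure on $S^3$ contains a pair of formally isotopic loose unknots that are not Legendrian isotopic. Further nontrivial families of contactomorphisms appear in \cite{Gi,FG}. In the other direction, Fern\'andez \cite{F} proved a complete $h$-principle when the Euler class violates the Thurston--Bennequin bound on a closed surface. We show that in general the $h$-principle fails as badly as it could, and that loose links admit no computable classification.

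\begin{rem}
Manifolds are oriented. Contact structures are positive and co-oriented, and links are ordered and oriented. We write $\Xi(M)$ for the space of all contact structures on $M$, with the $C^\infty$ topology.
\end{rem}

\begin{thm}\label{main.thm}
For every finite connected simplicial complex $K$ there are a closed, connected, irreducible 3-manifold $M$ and continuous maps
$$K\xrightarrow{\ i\ }\Xi(M)\xrightarrow{\ r\ }K$$
such that
\begin{enumerate}
\item every contact structure $i(y)$ is overtwisted,
\item $i$ is null-homotopic as a map to the space of plane fields, and
\item $r\circ i$ is homotopic to the identity.
\end{enumerate}
\end{thm}

A smooth isotopy $\psi_t$ from the identity to a contactomorphism of $\xi$ gives a loop $(\psi_t)_*\xi$. The contactomorphism is \emph{formally trivial} if some such loop contracts through plane fields. We say that a Legendrian link $L$ \emph{violates the Bennequin inequality locally} if it is a non-split link in a ball, and bounds in that ball a Seifert surface $\Sigma$ with $\tb(L)+|\rot(L)|>-\chi(\Sigma)$. For transverse links we require $\operatorname{sl}(L)>-\chi(\Sigma)$ instead. The basic example is the boundary of an overtwisted disk.

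\begin{thm}\label{links.thm}
Every finitely presented group $G$ is a retract of the group of formally trivial contact mapping classes of some closed irreducible overtwisted manifold $(M,\xi)$. Let $\varphi_g$ represent $g\in G$. If a Legendrian or transverse link $L$ violates the Bennequin inequality locally, then
$$\varphi_g(L)\text{ is contact isotopic to }\varphi_h(L)\iff g=h .$$
When $L$ is Legendrian, all the links $\varphi_g(L)$ are formally Legendrian isotopic, and isotopic as pseudo-Legendrian links.
\end{thm}

In particular $G$ acts freely on the contact isotopy classes of overtwisted disks. A universal choice of $G$ gives the following.

\begin{cor}\label{main.cor}
There is a closed irreducible overtwisted contact 3-manifold with the following properties.
\begin{enumerate}
\item Its contact mapping class group contains every finitely presented group.
\item There are contactomorphisms $\varphi_1,\dots,\varphi_k$ and a loose Legendrian unknot $L$ such that no algorithm decides, given a word $w$ in the $\varphi_j^{\pm1}$, whether $w(L)$ is Legendrian isotopic to $L$. The same holds for a loose transverse unknot.
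\item For each $n\geq2$ there are infinitely many loose $n$-component Legendrian links, no two of them Legendrian isotopic, which are isotopic as pseudo-Legendrian links, are Legendrian link-homotopic, and have Legendrian isotopic corresponding proper sublinks.
\end{enumerate}
\end{cor}

By contrast, Legendrian isotopy in the standard tight $S^3$ is decidable \cite{DP}. Part (3) shows that loose links can agree in every sense considered in \cite{CCC} and still be different.

The proof has two parts. In Section~\ref{family.sec} we build a Legendrian link in a tight manifold whose zigzags move subject to constraints that encode $K$. We then replace a neighborhood of each component by a left-handed trefoil exterior. The result is overtwisted, but the overtwisted disk is only visible near one vertex of $K$. In Section~\ref{invariant.sec} we show that away from this vertex the trefoil exteriors can always be found again and removed. This recovers the tight manifold and the positions of the zigzags, and so defines $r$.

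The constraints come from the twisted $n$-copies of Dalton--Etnyre--Traynor \cite{DET} and the connected sum formula of Etnyre--Honda \cite{EH2}. They are combined in the spirit of constraint logic \cite{HD}. The second part is a version for families of the state traversal method of Colin and Honda, as used in \cite{Co,EH2,EH3}. Its main input is the uniform thickness of negative torus knots \cite{EH3}. Our manifolds are graph manifolds, and we make no claim about hyperbolic ones.

\section{Background on Legendrian links and convex tori}\label{background.sec}

On the boundary of a solid torus with null-homologous core, the class $\lambda+s\mu$ has slope $s$, where $\lambda$ is the Seifert longitude and $\mu$ the meridian. The slope of a convex torus is that of its dividing curves. Thus a standard neighborhood of $L$ has slope $\tb(L)$. We put
$$d(L)=-1-\tb(L).$$
We use the following standard results. Facts (B)--(E) can be found in \cite{Ho1,EH1}; for (E) see also \cite[\S2.1]{HKM}.

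\begin{enumerate}
\item[(A)] The Bennequin inequalities hold in tight manifolds \cite{El92}. In particular $d\geq0$ for unknots. Connected sums and self-connected sums along Darboux balls preserve tightness \cite{Co}, and $d$ is additive under connected sum of Legendrian knots \cite{EH2}.
\item[(B)] If $W\subset W'$ are concentric solid tori with convex boundaries in a tight manifold, then their slopes are finite and that of $W$ is at most that of $W'$.
\item[(C)] A surface along which a Legendrian curve has twisting $t\leq0$ can be made convex without moving the curve, which then meets the dividing set $-2t$ times. A boundary-parallel dividing arc on a convex annulus destabilizes the adjacent boundary component, within any neighborhood of the annulus.
\item[(D)] A tight solid torus with convex boundary is determined, up to isotopy relative to the boundary, by the dividing set of a convex meridian disk. If the boundary has two longitudinal dividing curves, there is exactly one tight structure.
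\item[(E)] A tight $T^2\times I$ with convex boundary is \emph{nonrotative} if all its boundary-parallel convex tori have the same slope. Consider a convex annulus joining ruling curves on its two ends that meet each dividing curve once. Its dividing set contains an arc from one end to the other. The layer is isomorphic to the $S^1$-invariant structure determined by this dividing set.
\item[(F)] A Legendrian left-handed trefoil $J\subset S^3$ with maximal $\tb$ has $\tb(J)=-6$ and $\rot(J)=\pm1$ \cite{EH1}. Every solid torus in the standard $S^3$ representing this knot type can be thickened to a standard neighborhood of such a $J$ \cite[Theorem 1.2]{EH3}.
\end{enumerate}

\subsection{Parallel curves and stabilization}

\begin{lem}\label{parallel.lem}
Let $W$ be a solid torus with convex boundary in a tight manifold. Suppose that a Legendrian knot $L$ outside $W$ is joined, by an annulus outside $W$, to a longitude of integer slope $k$ on $\partial W$. If $\tb(L)\geq k$, then the slope of $W$ is at most $k$.
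\end{lem}

\begin{proof}
Stabilize $L$ until $\tb(L)=k$. Enlarge $W$ along the annulus to a solid torus $W'$ with $L\subset\partial W'$. The twisting of $L$ along $\partial W'$ is zero. By (C) we can make $\partial W'$ convex with dividing set disjoint from $L$, hence of slope $k$. Now apply (B).
\end{proof}

The next lemma is a form of the relation between $n$-copies and twisted $n$-copies in \cite{DET}. Let $W$ be a standard neighborhood of an unknot $U\subset S^3$ with $\tb(U)=-1$. Let $\ell_1,\dots,\ell_k$ be ruling curves of slope $-2$ on a slightly larger standard neighborhood. They are unknots with $\tb=-3$ and $\rot=0$.

\begin{lem}\label{trade.lem}
Let $U'\subset\Int W$ be a Legendrian knot with $\tb(U')=-2$, smoothly isotopic to $U$ in $W$. There are pairwise disjoint tubular neighborhoods $W_j$ of the $\ell_j$, disjoint from $U'$, such that in $W_j$ the knot $\ell_j$ is a stabilization of a Legendrian knot $\ell_j'$.
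\end{lem}

\begin{proof}
The contact framing of $U'$ has slope $-2$. So the $\ell_j$ are joined to $k$ contact push-offs of $U'$ by disjoint annuli that miss $U'$. Each annulus has twisting $-1$ along $\ell_j$ and $0$ along its other end. Once it is convex, it has a boundary-parallel dividing arc at $\ell_j$. Let $W_j$ be a thin neighborhood of the annulus and apply (C).
\end{proof}

\subsection{Connected sums}

Let $R$ be a connected sum of solid tori $W_1,\dots,W_k$, formed along small balls centered on their cores. The connected sum of the cores is the \emph{composite knot} of $R$. A \emph{$j$-th core} is a knot isotopic in $R$ to the core of $W_j$ pushed off the balls. By general position it does not matter how we push. The following is the splitting argument of \cite{EH2}, carried out inside $R$.

\begin{lem}\label{split.lem}
Suppose $R$ lies in a tight manifold in which the cores are null-homologous. If a Legendrian knot $L\subset\Int R$ is isotopic in $R$ to the composite knot, then there are Legendrian $j$-th cores $L_j\subset\Int R$ with $\sum_j d(L_j)=d(L)$.
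\end{lem}

\begin{proof}
Let $\nu$ be a standard neighborhood of $L$ with meridional rulings. Isotope the $k-1$ summing spheres so that, outside $\nu$, they are convex annuli bounded by rulings. A boundary-parallel dividing arc would destabilize a meridian to an unknot with $\tb=0$. Hence each annulus has exactly two dividing arcs, both running across it.

Add neighborhoods of the annuli to $\nu$ and round the edges. The boundary of the result consists of $k$ convex tori, each with two dividing curves of some integer slope $t_j$. Each of the $4(k-1)$ edges contributes $-\frac14$ of a meridian, so $\sum t_j=\tb(L)-(k-1)$. A Legendrian divide on the $j$-th torus is a $j$-th core with $\tb=t_j$.
\end{proof}

\section{Families of Legendrian Links and Contact Structures}\label{family.sec}

\subsection{Moving a missing zigzag}

Suppose a knot has a zigzag in each of $m$ balls, and we remove one zigzag. We need to move the vacancy among the balls, with any number of parameters, while the knot stays nearly fixed in the balls that are not in use. For zigzags of one sign this can be done by treating them as turns of a spiral.

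Let $P$ be the set of pairs $(a,s)\in[0,\frac12]^m\times[0,1]^m$ such that $\sum a_i=1$, and $s_i=1$ whenever $a_i>0$.

\begin{lem}\label{spiral.lem}
Let $\Gamma^+$ be a Legendrian knot with an open neighborhood $O^+$, and let $b_1,\dots,b_m\subset O^+$ be disjoint open balls meeting $\Gamma^+$. In each $b_i$ one can replace an arc of $\Gamma^+$ by a smoothly isotopic Legendrian arc whose twisting is lower by one, so that the resulting knot $\Gamma$ has the following property. For every neighborhood $O\subset O^+$ of $\Gamma$ there is a continuous family of Legendrian knots
$$\Gamma_{a,s}\subset O\cup\bigcup_{s_i>0}b_i,\qquad (a,s)\in P,$$
smoothly isotopic to $\Gamma^+$ in $O^+$, whose twisting is lower than that of $\Gamma^+$ by $m-1$.
\end{lem}

\begin{proof}
\textbf{Step 1: spirals.} On $\R\times\R^2$, with coordinate $x$ and polar coordinates $\rho\geq0$, $\theta\in\R/\Z$, take the contact form $\alpha=(1-\rho^2)dx+\rho^2d\theta$. Put $u=\rho^{-2}-1\in(-1,\infty]$. Off the axis $\ker\alpha=\ker(d\theta+u\,dx)$. For a function $h$ with $h'\geq0$ let
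$$\gamma(h)=\{\theta=-h(x),\ u=h'(x)\},\qquad \Sigma(h)=\{\theta=-h(x),\ h'(x)\leq u\leq\infty\}.$$
The curve $\gamma(h)$ is Legendrian. It is a graph over the $x$-axis with contact framing $\partial_\rho$, so each unit of increase of $h$ lowers the twisting by one. The strip $\Sigma(h)$ joins $\gamma(h)$ to the axis. Its characteristic foliation consists of the segments $x=\text{const}$ and is singular only along $\gamma(h)$.

Over a compact interval, $\Sigma(h)$ can be \emph{squeezed} into any neighborhood of $\gamma(h)$ by a contact isotopy that is supported near $\Sigma(h)$, fixes $\gamma(h)$, and changes $x$ by at most $4$. To see this, extend the strip slightly past the axis. A vector field on it that is tangent to the segments and vanishes near $\gamma(h)$ extends to a contact vector field supported near its support: use a Hamiltonian that vanishes on the strip and has the appropriate normal derivative. Slide the segments toward $\gamma(h)$, first over the even unit intervals and then over the odd ones. Each of the two rounds can be supported in disjoint slabs of width less than $2$.

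\textbf{Step 2: the knot $\Gamma$.} Choose intervals $I_1,\dots,I_m\subset(0,l)$ at mutual distance more than $20$. Identify a neighborhood of a long arc of $\gamma(0)$ with a neighborhood in $O^+$ of an arc of $\Gamma^+$. After renumbering, we may assume that the $10$-neighborhood of $I_i$ in $\gamma(0)$ goes into $b_i$. Precomposing with a squeezing of $\Sigma(0)$, we get a contact embedding
$$e:(-10,l+10)\times D\to O^+,\qquad e^{-1}(\Gamma^+)=\gamma(0),$$
which sends the part over the $5$-neighborhood of $I_i$ into $b_i$. Here $D$ is a thin neighborhood of the segment $\{\theta=0,\ u\geq0\}$. We take it of the form $D=\{u>\phi(\theta)\}$, where $\phi$ is smooth, slightly negative at $0$, and large away from $0$.

Choose nondecreasing functions $f_i$ that rise from $0$ to $1$ within $\Int I_i$, and put $f=\sum f_i$. Taking them steep whenever their values are not near an integer, we arrange that $f'>\phi(-f)$. Then $\Sigma(f)\subset\R\times D$. Define $\Gamma$ by replacing $e(\gamma(0))$ with $e(\gamma(f))$.

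Given $O$, choose a squeezing $\Psi$ of $\Sigma(f)$, supported in the domain of $e$, and a neighborhood $\Omega$ of $\Sigma(f)|_{[0,l]}$ in that domain with $e\Psi(\Omega)\subset O$. Note that $e\Psi(I_i\times D)\subset b_i$.

\textbf{Step 3: the family.} Let $k$ be a smooth function equal to $0$ for $x\leq0$ and to $1$ for $x\geq l$, with $k'>0$ on $(0,l)$. Put $k_a=k-2\sum a_if_i$. Since $a_i\leq\frac12$, we have $(f+k_a)'\geq k'$. Also $k_a'=k'$ outside those $I_i$ with $a_i>0$. Fix a compact interval $X\subset(0,l)$ containing all $I_i$, outside which $k$ is within $\frac14$ of an integer, and let $c=\min_Xk'>0$.

For small $\varepsilon$ choose an increasing diffeomorphism $\kappa$ of $\R$ with $\kappa(0)=0$ and $\kappa(t+1)=\kappa(t)+1$, as follows. At every $t$, either $\kappa(t)$ is within $\varepsilon$ of an integer or $\kappa'(t)>1/\varepsilon$. The first alternative holds whenever $t$ is within $\frac14$ of an integer. Define
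$$h_a^1=\kappa\circ(f+k_a),\qquad h_a^0=f+\kappa\circ k_a,$$
the second function being considered only outside those $I_i$ with $a_i>0$. The two agree wherever $f$ is an integer, in particular outside $\bigcup I_i$ and near the ends of each $I_i$.

Along $\gamma(h_a^0)$ we have $u\geq f'$, and either $\theta$ is within $\varepsilon$ of $-f$ or $u\geq c/\varepsilon$. So for small $\varepsilon$ this curve lies in $\Omega$ over $[0,l]$, for all $a$. In the same way $\gamma(h_a^1)$ is close to $\Sigma(0)$, hence lies in $\R\times D$.

Let $h_{a,s}=h_a^1$, except on those $I_i$ with $a_i=0$, where we set
$$h_{a,s}^{-1}=(1-s_i)(h_a^0)^{-1}+s_i(h_a^1)^{-1}.$$
This depends continuously on $(a,s)\in P$. When $h'>0$, the condition $\gamma(h)\subset\R\times D$ reads $\phi(-t)\,(h^{-1})'(t)<1$, which is convex in $h^{-1}$. So $\gamma(h_{a,s})\subset\R\times D$. The function $h_{a,s}$ equals $0$ for $x\leq0$ and $m-1$ for $x\geq l$. Replacing $e(\gamma(0))$ by $e\Psi(\gamma(h_{a,s}))$ defines $\Gamma_{a,s}$. It has the right smooth type because it comes from a graph in $\R\times D$ and $D$ is a disk.
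\end{proof}

\subsection{The link associated to a complex}\label{link.sec}

Only the homotopy type of $K$ matters. After barycentric subdivision $K$ is flag, so any set of pairwise joined vertices spans a simplex. Attach to $K$ a path of three edges. Call its free end $p_0$ and the next vertex $p_1$. Now no vertex is joined to all the others.

Take two \emph{sites} over each vertex of $K$, say $m$ in all, and one further site $*$ over $p_0$. Write $\pi(v)$ for the vertex below a site $v$. Sites $v,w$ \emph{conflict} if $\pi(v)$ and $\pi(w)$ are distinct and not joined by an edge.

For each site $v$ take a standard sphere $S^3_v$ containing $U_v\subset W_v$ as in Lemma~\ref{trade.lem}, with one ruling curve $\ell_{vw}$ for each site $w$ in conflict with $v$. We make the following choices in order.

\begin{enumerate}
\item Join the $m$ spheres with $v\neq*$ in a chain, along Darboux balls in $\Int W_v$ centered on $U_v$. Let $\Gamma^+=\#U_v$ and $O^+=\Int(\#W_v)$. Apply Lemma~\ref{spiral.lem} with one ball $b_v\subset W_v$ for each $v\neq*$. The change made in $b_v$ turns $U_v$ into a knot $U_v'$ with $\tb=-2$. Let $U_*'\subset\Int W_*$ be a stabilization of $U_*$.

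\item Apply Lemma~\ref{trade.lem} to $U_v'$, obtaining solid tori $W_{vw}$ and knots $\ell_{vw}'$. A contact isotopy preserving $U_v'$ pushes the $W_{vw}$ off the Darboux balls of (1). Choose a thin tubular neighborhood $W_v^-\subset\Int W_v$ of $U_v'$ that contains these Darboux balls in its interior and misses every $W_{vw}$. Choose thin tubular neighborhoods $W_{vw}^-\subset\Int W_{vw}$ of the $\ell_{vw}$ that miss $W_v$.

\item We may assume that $\ell_{vw}$ and $\ell_{vw}'$ agree outside a small ball. Orient them so that the stabilization is negative. For each conflicting pair $\{v,w\}$, join $S^3_v$ to $S^3_w$ along Darboux balls in $\Int W_{vw}^-$ and $\Int W_{wv}^-$, centered on the common arcs.
\end{enumerate}

The result is a closed connected tight manifold $(N,\zeta)$. It contains the pairwise disjoint regions
$$R_0=\#_{v\neq*}W_v^-,\qquad R_{\{v,w\}}=W_{vw}\# W_{wv},\qquad R_*=W_*^-,$$
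with one region $R_{\{v,w\}}$ for each conflicting pair. We denote a general one by $R_c$, and label its cores by sites.

We now let these regions move. For each site choose a smooth isotopy $H^v_t$ of $S^3_v$, $t\geq0$, which is the identity near the summing balls. It is stationary except in two intervals:
\begin{itemize}
\item for $1\leq t\leq2$ it shrinks each $W_{vw}$ onto $W_{vw}^-$, fixing $W_v^-$ and the $W_{vw}^-$;
\item for $2\leq t\leq3$, if $v\neq*$, it expands $W_v^-$ onto $W_v$, fixing the $W_{vw}^-$.
\end{itemize}
Let $\Delta\supset K$ be the full simplex on the vertices of $K$, with barycentric coordinates $y_p$. Fix $\delta>0$ with $4\delta$ less than the reciprocal of the number of vertices, and put $t_v=y_{\pi(v)}/\delta$. The maps $H^v_{t_v}$ combine to a diffeomorphism $H_y$ of $N$ for each $y\in\Delta$. In each region $H_y(R_c)$ we place a Legendrian knot $\Lambda_c(y)$.

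For $v\neq*$ let $s_v=\min(1,\max(t_v-3,0))$, and let the $a_v$ be proportional to $\max(t_v-4,0)$ with sum $1$. These sites come in pairs, so $a_v\leq\frac12$ and $(a,s)\in P$. Set $\Lambda_0(y)=\Gamma_{a,s}$, using $O=\Int R_0$. This knot is defined for all $y\in\Delta$ and lies in $\Int H_y(R_0)$. It has the type of the composite knot at the barycenter, where $\Int H_y(R_0)=O^+$, and hence for all $y$.

Let $c=\{v,w\}$ and $y\in K$. Then $t_vt_w=0$, so $(t_v,t_w)$ is determined by $\tau=t_v-t_w$. Set $\Lambda_c(y)=\ell_{vw}\#\ell_{wv}'$ for $\tau\geq1$, and $\Lambda_c(y)=\ell_{vw}'\#\ell_{wv}$ for $\tau\leq-1$. For $|\tau|\leq1$ we have $H_y(R_c)=R_c$, and we join these two knots by sliding the zigzag inside $R_c$. Finally set $\Lambda_*(y)=U_*'$. Thus
\begin{equation}\label{defect.eq}
d(\Lambda_0)=m-1,\qquad d(\Lambda_{\{v,w\}})=3,\qquad d(\Lambda_*)=1 .
\end{equation}

For each $c$, the contact manifold $(R_c,H_y^*\zeta)$ and its Legendrian knot $H_y^{-1}\Lambda_c(y)$ depend only on a parameter in a contractible space: $\Delta$, an interval, or a point. By the Legendrian neighborhood theorem and isotopy extension, there are diffeomorphisms of $R_c$, depending on the same parameter, that make the knot and the contact structure near it constant. They are supported in $\Int R_c$ and isotopic there to the identity.

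We obtain a family $\zeta_y$, $y\in K$, of tight contact structures on $N$. It is constant on neighborhoods $\nu_c\subset\Int R_c$ of fixed Legendrian knots $\Lambda_c$. For $c\neq*$, add a contact push-off $\Lambda_c'\subset\nu_c$ of $\Lambda_c$. Let $\Lambda$ be the link formed by all the $\Lambda_c$ and $\Lambda_c'$.

\subsection{The overtwisted family}

Let $B\subset S^3$ be the exterior of a standard neighborhood of the trefoil $J$ in (F). Its dividing slope $-6$ is the slope of the fiber of its Seifert fibration. For each component $\Lambda_j$ of $\Lambda$, remove a small standard neighborhood and glue in a copy $B_j$ of $B$. We glue so that the slopes $\tb(\Lambda_j)$ and $\tb(\Lambda_j)+1$ go to the slope $-6$ and to the meridian of $J$, respectively. The dividing sets then match, and by Giroux flexibility so do the contact structures. This defines a closed manifold $M$ and contact structures $\xi_y=i(y)$ for $y\in K$.

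\begin{prop}\label{family.prop}
The manifold $M$ is Haken and $\pi_1(M)$ has trivial center. Every $\xi_y$ is overtwisted, and the family contracts through plane fields.
\end{prop}

\begin{proof}
Tori cut $M$ into Seifert pieces with incompressible boundary. These are the exteriors of the torus links $U_v\cup\bigcup_w\ell_{vw}$, the exteriors of the composite knots in the $R_c$ with $c\neq*$, one product of a pair of pants with $S^1$ for each push-off, and the $B_j$. So $M$ is Haken. The first kind of piece has fiber slope $-2$. The second is a planar surface times $S^1$, with meridional fiber. A central element of $\pi_1(M)$ would be a power of both fibers on a common torus, so it is trivial.

Take $y=p_0$. Then $t_*>4$, so $W_*$ misses every $H_y(R_c)$ with $c\neq*$. Hence $(M,\xi_y)$ contains $B_*$ together with the basic slice, from slope $-2$ to slope $-1$, that lies between the neighborhood of $U_*'$ and $\partial W_*$. The union $\widehat B$ is a trefoil exterior with two meridional dividing curves, as in \cite{SV}.

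A longitudinal ruling curve $\ell\subset\partial\widehat B$ has $\tb(\ell)=-1$ and bounds a surface of genus one. The longitudinal ruling on $\partial B_*$ has rotation number $\rot(J)=\pm1$. The relative Euler class of a basic slice is dual to the difference of primitive vectors in its two dividing directions \cite{Ho1}. These meet the longitude $6$ times and once. Therefore $|\rot(\ell)|\geq6-1-1=4$, and $\tb(\ell)+|\rot(\ell)|>1$. So $\xi_{p_0}$ is overtwisted, and by Gray's theorem so is every $\xi_y$.

Outside the regions $R_{\{v,w\}}$, the structure $\zeta_y$ is already defined for all $y\in\Delta$. On $R_c$ with $c=\{v,w\}$ it is defined for $(t_v,t_w)$ in two adjacent sides of a square. Its values on $\partial R_c\cup\nu_c$ are defined over the whole square. The square deformation retracts onto those sides, so the homotopy extension property extends the family over the square as plane fields with these values. Thus $\xi_y$ extends over the contractible space $\Delta$ as a family of plane fields.
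\end{proof}

\section{An Invariant of Families of Contact Structures}\label{invariant.sec}

We now construct $r$. Enlarge each $B_j$ twice by thin collars:
$$B_j\subset\Int B_j^1,\qquad B_j^1\subset\Int B_j^2 .$$
Then $M\setminus\bigcup B_j^2=N\setminus\bigcup V_j$, where the $V_j$ are disjoint tubular neighborhoods of the $\Lambda_j$, each inside the relevant $\nu_c$. In what follows $\xi$ is an \emph{arbitrary} contact structure on $M$.

\begin{defn}
A \emph{block} in $B_j^2$ is a compact submanifold $B'\subset\Int B_j^2$ such that $B_j^2\setminus\Int B'$ is a collar of $\partial B_j^2$, and $(B',\xi)$ is contactomorphic to the exterior of a standard neighborhood of a left-handed trefoil with $\tb=-6$ in $S^3$. A \emph{system} $F$ is a choice of one block for each $j$.
\end{defn}

The dividing curves of a block are Seifert fibers, so they have slope $\tb(\Lambda_j)$. Given a system $F$, remove its blocks and glue in the tight solid tori of (D), with the meridians of the $\Lambda_j$. This gives a contact structure $\zeta_F$ on $N$, well defined up to diffeomorphisms supported in the $V_j$. The new solid tori have Legendrian cores $L_j\subset V_j$ with $\tb(L_j)=\tb(\Lambda_j)$.

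\begin{defn}
The system $F$ is \emph{tight} if $\zeta_F$ is tight. In that case a site $v\neq*$ is \emph{active} if $(\Int R_0,\zeta_F)$ contains a Legendrian $v$-th core with $\tb=-1$. We write $A(F)$ for the set of active sites. The system is \emph{narrow} if, for every $j$, each convex boundary-parallel torus in $\Int B_j^2$ that encloses the block has slope $\tb(\Lambda_j)$.
\end{defn}

The set $A(F)$ is well defined, since a $v$-th core can be smoothly isotoped off the $V_j$.

\begin{lem}\label{active.lem}
If $F$ is tight, then $\pi(A(F))$ is nonempty and spans a simplex of $K$. If moreover $\pi(A(F))\not\subset\{p_0,p_1\}$, then $F$ is narrow.
\end{lem}

\begin{proof}
By Lemma~\ref{split.lem} and \eqref{defect.eq}, $R_0$ contains $m$ Legendrian cores whose values of $d$ sum to $m-1$. They are unknots in $N$, so each has $d\geq0$. Hence one has $d=0$, and some site is active.

Let $\{v,w\}$ be a conflicting pair. In the same way $R_{\{v,w\}}$ contains two Legendrian cores whose values of $d$ sum to $3$. One of them, say the $v$-th, has $\tb\geq-2$. It is joined by an annulus to the longitude of slope $-2$ of any $v$-th core of $R_0$, or of $R_*$ if $v=*$. Indeed this holds for $U_v'$ and $\ell_{vw}$, and the regions are disjoint. By Lemma~\ref{parallel.lem}, every solid torus in $R_0$ (or $R_*$) with convex boundary and with a $v$-th core as its core has slope at most $-2$. For $v\neq*$ this says that $v$ is not active.

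So conflicting sites are never both active. As $K$ is flag, this proves the first assertion.

Now let $w$ be active with $\pi(w)\notin\{p_0,p_1\}$. A torus as in the definition of narrowness bounds a solid torus in $(V_j,\zeta_F)$, whose slope is at least $\tb(\Lambda_j)$ by (B). If $j\neq*$, the opposite inequality follows from Lemma~\ref{parallel.lem}, applied to the Legendrian core for the other member of the pair $\Lambda_c,\Lambda_c'$. If $j=*$, apply the second paragraph to the conflicting pair $\{*,w\}$. Since $w$ is active, the bound on slopes must hold at $*$, and it is $-2=\tb(\Lambda_*)$.
\end{proof}

The next proposition is the main step. Part (2) is an instance of Honda's disk-equivalence of nonrotative layers \cite{Ho2}, and we prove it by his method of templates.

\begin{prop}\label{exchange.prop}
Suppose $\xi$ has a tight narrow system $F$. Then
\begin{enumerate}
\item $\xi$ is tight on each $\Int B_j^2$, and each $\Int B_j^1$ contains a block;
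\item every system $F'$ for $\xi$ is tight, and $A(F')=A(F)$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $j$ and let $B'$ be the block of $F$. Choose a convex torus $T\subset\Int B_j^2$ parallel and as close as we wish to the boundary. Let $Q\supset B'\cup B_j^1$ be the region it bounds. Put $T$ in standard form, ruled by meridians of $V_j$, and let $2n$ be the number of its dividing curves.

The collar $C=Q\setminus\Int B'$ is tight because $F$ is, and nonrotative because $F$ is narrow. By (E) it is described by the dividing set of a meridional annulus. This consists of two arcs running across and $n-1$ arcs with both ends on $T$. Capping the inner end with a disk carrying one arc gives a crossingless matching $\mathfrak m$ of $2n$ points. It is the dividing set of a meridian disk of the solid torus bounded by $T$ in $(N,\zeta_F)$.

Call a crossingless matching $\mathfrak t$ of the same points in an outer disk a \emph{template} for $\mathfrak m$ if $\mathfrak m\cup\mathfrak t$ is a single circle. Templates exist. In fact, for $n\geq2$, any two neighboring points not matched by $\mathfrak m$ are matched by some template: join them and use induction on $n$.

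Given a template, puncture the outer disk at a point of $\mathfrak t$, and let $Z$ be the $S^1$-invariant layer over the resulting annulus. Attach $Z$ to $Q$ along $T$. The dividing set of $C\cup Z$ consists of two arcs running across, so $C\cup Z$ is an $I$-invariant collar of $\partial B'$. Therefore $Q\cup Z$ embeds in the standard $S^3$ as the exterior of a standard neighborhood of a trefoil with $\tb=-6$.

In particular $Q$ is tight. Such regions exhaust $\Int B_j^2$, so this set is tight. By (F), the solid torus $S^3\setminus\Int B_j$ thickens to a standard neighborhood of a trefoil with $\tb=-6$. Its exterior is a block contained in $B_j\subset\Int B_j^1$. This proves (1).

For (2), choose $T$ so that $\Int Q$ also contains the block $B''$ of $F'$, and put $C'=Q\setminus\Int B''$. In $S^3$ the layer $C'\cup Z$ lies between two solid tori of slope $-6$. So it is tight, and nonrotative by (B). The same is then true of $C'$, which therefore defines a matching $\mathfrak m'$. By (E) the dividing set of $C'\cup Z$ has an arc running across. It has no closed component, since one would have to be contractible. So it consists of two arcs running across, and $\mathfrak m'\cup\mathfrak t$ is a single circle. Thus every template for $\mathfrak m$ is a template for $\mathfrak m'$.

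This forces $\mathfrak m'=\mathfrak m$, by induction on $n$. For $n\geq2$ take two neighboring points matched by $\mathfrak m'$. They are also matched by $\mathfrak m$, since otherwise a template for $\mathfrak m$ that matches them would not be a template for $\mathfrak m'$. Delete this common arc. The hypothesis passes to the smaller matchings, because an outer matching extends over the two deleted points by rerouting an adjacent strand through them, without changing the number of circles.

Consider the two solid tori bounded by $T$ in $(N,\zeta_F)$ and $(N,\zeta_{F'})$. Both are tight, since attaching $Z$ makes them standard. They have meridian disks with the same dividing set, so they are isomorphic relative to $T$ by (D). Doing this for all $j$, we see that $\zeta_F$ and $\zeta_{F'}$ differ by a diffeomorphism supported in $\bigcup V_j$. This proves (2).
\end{proof}

For a vertex $p$ of $K$ define
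$$\mathcal U_p=\{\xi\in\Xi(M): p\in\pi(A(F))\text{ for some tight system }F\text{ for }\xi\},\qquad \mathcal N=\bigcup_{p\neq p_0,p_1}\mathcal U_p .$$

\begin{lem}\label{closure.lem}
Each $\mathcal U_p$ is open, and $\overline{\mathcal N}\subset\bigcup_p\mathcal U_p$.
\end{lem}

\begin{proof}
By Gray's theorem, a structure $\xi'$ close to $\xi$ equals $\psi_*\xi$ for a diffeomorphism $\psi$ close to the identity. If $F$ is a tight system for $\xi$, then $\psi(F)$ is a tight system for $\xi'$. The induced contactomorphism of $N$ is close to the identity outside a small neighborhood of $\bigcup V_j$. Hence it carries a given Legendrian $v$-th core of $R_0$ to another. So $\mathcal U_p$ is open.

Let $\xi\in\overline{\mathcal N}$. Choose $\xi'\in\mathcal N$ so close that $\xi=\psi_*\xi'$ with $\psi(B_j^1)\subset\Int B_j^2$ for all $j$. By Lemma~\ref{active.lem} and Proposition~\ref{exchange.prop}, $\xi'$ has a tight system inside $\bigcup B_j^1$. Its image under $\psi$ is a tight system for $\xi$, and this has an active site.
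\end{proof}

\begin{proof}[Proof of Theorem~\ref{main.thm}]
Parts (1) and (2) are in Proposition~\ref{family.prop}. Enlarge $\mathcal U_{p_0}$ by adding $\Xi(M)\setminus\overline{\mathcal N}$. By Lemma~\ref{closure.lem} the sets $\mathcal U_p$ now form an open cover of $\Xi(M)$.

For each $\xi$, the set $\sigma(\xi)=\{p:\xi\in\mathcal U_p\}$ spans a simplex of $K$. Indeed, if $\xi\notin\mathcal N$, then $\sigma(\xi)\subset\{p_0,p_1\}$. If $\xi\in\mathcal N$, then $\sigma(\xi)=\pi(A(F))$ for a single tight system $F$, by Lemma~\ref{active.lem} and Proposition~\ref{exchange.prop}. Since $\Xi(M)$ is metrizable, there is a partition of unity subordinate to the cover. Read as barycentric coordinates, it is a continuous map $r:\Xi(M)\to K$.

For $\xi_y$ the original blocks $B_j$ form a tight system, with $\zeta_F=\zeta_y$. If $v\neq*$ and $t_v\geq3$, then $H_y(R_0)$ contains all of $W_v$ outside the summing balls. Pushing $U_v$ off these Darboux balls by a Legendrian isotopy shows that $v$ is active. Let $q(y)\in K$ have coordinates proportional to $\max(y_p-4\delta,0)$. Both $q(y)$ and $r(\xi_y)$ lie in the simplex spanned by $\sigma(\xi_y)$, and $q(y)$ lies in every simplex containing $y$. Linear homotopies give $r\circ i\simeq q\simeq\mathrm{id}_K$.
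\end{proof}

We need one more property of $r$. Fix a metric on $M$.

\begin{prop}\label{small.prop}
There is $\varepsilon>0$ such that $r(\xi)$ lies in the edge $[p_0,p_1]$ whenever $\xi$ is overtwisted on a set of diameter less than $\varepsilon$.
\end{prop}

\begin{proof}
Let $\xi\in\mathcal N$. By Proposition~\ref{exchange.prop}, $\xi$ is tight on each $\Int B_j^2$. It has a tight system inside $\bigcup B_j^1$, so it is also tight on $M\setminus\bigcup B_j^1$. Take for $\varepsilon$ a Lebesgue number of this open cover of $M$. A structure as in the statement is then not in $\mathcal N$.
\end{proof}

\section{Examples}\label{examples.sec}

\begin{proof}[Proof of Theorem~\ref{links.thm}]
Apply the construction to a finite complex with $\pi_1(K)=G$, and let $\xi=\xi_{p_0}$. For a closed Haken manifold, $\Diff_0(M)$ is aspherical and its fundamental group is the center of $\pi_1(M)$ \cite{Ha1,Ha2,Iv}. By Proposition~\ref{family.prop} it is weakly contractible here. Gray's fibration $\Diff_0(M)\to\Xi(M)$ therefore gives
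$$\pi_0\big(\Cont(M,\xi)\cap\Diff_0(M)\big)\cong\pi_1(\Xi(M),\xi).$$
By Theorem~\ref{main.thm}, $i_*$ embeds $G$ in the formally trivial classes, and $r_*$ is a left inverse. Let $\varphi_g$ represent $i_*(g)$.

Suppose $L$ violates the Bennequin inequality in a ball $Z$, with Seifert surface $\Sigma$. It suffices to show that $r_*[\varphi]=1$ whenever $\varphi\in\Cont(M,\xi)\cap\Diff_0(M)$ and $\varphi(L)$ is contact isotopic to $L$. We may assume $\varphi(L)=L$. Let $\psi_t$ be a smooth isotopy from the identity to $\varphi$. The loop $(\psi_t)_*\xi$ represents $[\varphi]$, and is overtwisted on the balls $\psi_t(Z)$.

The exterior of $L$ is the connected sum of two irreducible manifolds, namely $M$ and the exterior of a non-split link in $S^3$. Its essential sphere is therefore unique up to isotopy. So an isotopy fixed near $L$ moves $Z$ to $\varphi(Z)$. Every ball along the way contains $L$ and an isotopic copy of $\Sigma$, and so $\xi$ is overtwisted on it. Following these balls backwards with $\xi$ held constant, we represent $[\varphi]$ by a loop of contact structures that are overtwisted on a \emph{loop} of balls.

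By Cerf's theorem \cite{Ce}, the balls are the images of a loop of embeddings of $D^3$. Shrink them radially and extend to a family of ambient isotopies. This freely homotopes our loop to one in which every structure is overtwisted on a set of diameter less than $\varepsilon$. By Proposition~\ref{small.prop}, $r$ maps the new loop into an edge. Hence $r_*[\varphi]=1$.

Finally let $L$ be Legendrian, and let $\psi_t$ join the identity to $\varphi_g$. The tangent vectors of $\psi_t(L)$ lie in $(\psi_t)_*\xi$. A contraction of this loop through plane fields deforms them through nonzero vectors into $\xi$, relative to $t=0,1$. This is a formal Legendrian isotopy from $L$ to $\varphi_g(L)$. Nonzero vectors in $\xi$ are transverse to a co-orienting field $V$, and transversality to $V$ is an open ample condition on curves. Gromov's theorem on directed embeddings, in its parametric form \cite[\S19.4]{EM}, gives an isotopy through $V$-transverse links.
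\end{proof}

For the rest of the section, let $G$ be a finitely presented group containing every finitely presented group \cite{Hi}, and let $(M,\xi)$ be given by Theorem~\ref{links.thm}. This gives part (1) of Corollary~\ref{main.cor}. The two examples below give the other parts.

\begin{ex}{\bf Loose unknots with undecidable isotopy problem}

Let $L$ be the boundary of an overtwisted disk, so that $\tb(L)=0$ and $\rot(L)=\pm1$. It misses a parallel overtwisted disk, so it is loose, and it violates the Bennequin inequality locally. Let $\varphi_1,\dots,\varphi_k$ represent generators of $G$. By Theorem~\ref{links.thm}, $w(L)$ is Legendrian isotopic to $L$ exactly when $w=1$ in $G$. By the Novikov--Boone theorem \cite[Chapter 12]{Ro}, $G$ contains a finitely presented group with unsolvable word problem, so its own word problem is unsolvable. The same argument applies to the transverse push-off of $L$ with $\operatorname{sl}=1$.
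\end{ex}

\begin{ex}{\bf Non-simple links with standard proper sublinks}

Choose a Darboux ball and two overtwisted disks $D,D'$, all disjoint. In the Darboux ball place $n-1$ split copies $U_j\cup\ell_j$ of the two-component link in Lemma~\ref{trade.lem}. Each bounds an annulus, along which $U_j$ has twisting $1$ and $\ell_j$ has twisting $-1$. Put
$$L=U_1\cup\dots\cup U_{n-1}\cup(\ell_1\#\cdots\#\ell_{n-1}\#\partial D),$$
forming the sums in a ball $Z$ that contains the Darboux ball and $D$ and misses $D'$. The link is loose. It is non-split, since the last component links all the others.

The boundary connected sum of the annuli and $D$ is a Seifert surface with $\chi=2-n$. Along it each $U_j$ has twisting $1$ and the last component has twisting $0$. Hence $\tb(L)=n-1>-\chi$. By Theorem~\ref{links.thm}, the links $\varphi_g(L)$ are pairwise distinct and are isotopic as pseudo-Legendrian links. They are therefore Legendrian link-homotopic \cite[\S5]{CCC}.

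Every proper sublink of $L$ is Legendrian isotopic into the Darboux ball. This is clear if the last component is omitted. If $U_j$ is omitted, replace the summands $\ell_j$ and $\partial D$ by one unknot in the Darboux ball with $\tb=-2$ and $\rot=\rot(\partial D)$. The new link is smoothly isotopic to the old one in $Z$, and corresponding components have the same $\tb$ and $\rot$. So the two are formally isotopic in $Z$. Both miss $D'$, and thus they are Legendrian isotopic by \cite[Theorem 7.19]{CE}, applied to links as in \cite[\S5]{CCC}.

The restriction of $\varphi_g$ to a Darboux ball is contact isotopic to the inclusion \cite[Theorem 2.6.7]{Ge}. Therefore every proper sublink of $\varphi_g(L)$ is Legendrian isotopic to the corresponding sublink of $L$.
\end{ex}

\end{document}
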